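\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\allowdisplaybreaks

\renewcommand\AA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\G{\mathsf{G}}
\newcommand\GL{\mathsf{GL}}
\newcommand\SL{\mathsf{SL}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fp{\mathfrak{p}}
\newcommand\bw{\mathbf{w}}
\newcommand\rmd{\,\mathrm{d}}
\newcommand\rme{\mathrm{e}}
\newcommand\rmi{\mathrm{i}}
\newcommand\bs{\backslash}
\newcommand\el{\mathrm{ell}}
\newcommand\id{\mathrm{id}}
\newcommand\cusp{\mathrm{cusp}}
\newcommand\cont{\mathrm{cont}}
\newcommand\hyp{\mathrm{hyp}}
\newcommand\unip{\mathrm{unip}}
\newcommand\wt{\mathrm{wt}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\num{num}
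\DeclareMathOperator\den{den}
\DeclareMathOperator\rad{rad}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Poisson summation for the whole trace formula]{Beyond endoscopy for $\GL_2$ over number fields: Poisson summation for the whole trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frenkel, Langlands and Ng\^o proposed to remove the $1$-dimensional representations from the trace formula by Poisson summation in the trace. For the elliptic part of $\GL_2$ over $\QQ$ this was done by Altu\u{g} and, with ramification, by Cheng. Their formulas contain auxiliary terms and leave the non-elliptic terms aside. We prove a Poisson summation formula for the whole trace formula of $\GL_2$, over every number field and with arbitrary ramification. The dual terms are the unmodified ad\`elic Fourier transforms of the orbital integrals. When the nonzero frequencies are ordered by their numerators, their regularized sum is the cuspidal trace, minus the identity term, plus one quarter of the traces of the Eisenstein series at the center. No weighted orbital integral, intertwining operator or completion term remains. A second ordering of the same series gives the elliptic part minus the $1$-dimensional term, with no further term.
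\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $F$ be a number field with ad\`ele ring $\AA$, let $\G=\GL_2$, and let $f=\bigotimes_v f_v\in C_c^\infty(\G(\AA))$. We give $\G(F)\bs\G(\AA)^1$ volume $1$ and write $I_\cusp(f)$ for the trace of $f|_{\G(\AA)^1}$ on its cuspidal spectrum. Langlands' \emph{Beyond Endoscopy} program \cite{Lan04} studies averages of $I_\cusp(f)$ over Hecke operators. The trace formula only gives $I_\cusp(f)$ together with the much larger traces of the $1$-dimensional representations $\mu$. These have to be located on the geometric side and cancelled.

Frenkel, Langlands and Ng\^o \cite{FLN10} suggested indexing conjugacy classes by the trace $T$ and the determinant $N$, and applying Poisson summation in $T$. The dual terms are
\begin{equation}\label{eq:defP}
P_f(\xi)=\sum_{N\in F^\times}\int_{\G_N(\AA)}f(g)\psi(-\xi\Tr g)\rmd_Ng\qquad(\xi\in F).
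\end{equation}
Here $\psi$ is the standard character of $\AA/F$, and $\rmd_Ng$ is the Tamagawa measure on the $\SL_2$-coset $\G_N=\{\det=N\}$. Each $P_f(\xi)$ is an invariant distribution, given by a finite sum of absolutely convergent Euler products, and
\[
P_f(0)=\sum_\mu\Tr(\mu(f)).
\]
One would like $\sum_\xi P_f(\xi)$ to be the elliptic part $I_\el(f)$. However, the product of the local orbital integrals diverges whenever $X^2-TX+N$ is reducible, and the formula cannot hold as it stands; see \cite{Lan13,Art17}.

Altu\u{g} \cite{Alt15} got around this over $\QQ$ by inserting an approximate functional equation, which changes the dual terms. Cheng extended his result to test functions $f^n$ that are arbitrary on a finite set $S_0\ni 2,\infty$ and are the normalized $n^{\mathrm{th}}$ Hecke operator outside $S_0$.

\begin{theorem}[Cheng, {\cite[Theorem 1.2]{Che25}}]\label{thm:cheng}
For $F=\QQ$ we have
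\[
I_\el(f^n)=\sum_\mu\Tr(\mu(f^n))-\frac12\sum_\mu\Tr((\xi_0\otimes\mu)(f^n))-\Sigma(\square)+\Sigma(0)+\Sigma(\xi\neq0),
\]
where $\xi_0$ is unitarily induced from the trivial character of the Borel subgroup.
\end{theorem}

The term $\Sigma(\square)$ is added to fill in the reducible polynomials, $\Sigma(0)$ consists of the contour integrals left over from the zero frequency, and $\Sigma(\xi\neq0)$ collects the other frequencies. All three depend on the approximate functional equation. The hyperbolic, unipotent and continuous terms of the trace formula are not covered. Cheng treats them separately, after averaging over $n$, in \cite{Che26a,Che26b}. For the place of these supplementary terms in the program, see \cite[Section 6]{Art18}.

Poisson summation on the elliptic part has also been carried out for a class of totally real fields \cite{EELKW24}, for $\GL_3$ over $\QQ$ \cite{DE26,Lee26}, and by the Jacquet--Zagier method \cite{War26}. Wong \cite{Won25} states an ad\`elic formula for the elliptic part with a completion term and an unregularized dual sum (compare Remark~\ref{rem:necessary}). He also states a version for the full trace formula, in which the non-elliptic terms remain as a truncated integral.

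\subsection{The main result and the strategy of the proof}
We evaluate the series $\sum_{\xi\neq0}P_f(\xi)$ itself. For a finite set $S$ of places containing the archimedean ones and $\xi\in F^\times$, put
\[
\num_S(\xi)=\prod_{v\notin S}\max(1,|\xi|_v^{-1}),\qquad
\den_S(\xi)=\prod_{v\notin S}\max(1,|\xi|_v),\qquad
\rad_S(\xi)=\prod_{\substack{v\notin S\\|\xi|_v>1}}q_v .
\]
These are the norms of the numerator, of the denominator, and of the radical of the denominator, away from $S$. Let $\zeta^S$ be the partial Dedekind zeta function, and define $r_S,\gamma_S,c_S$ by
\begin{equation}\label{eq:constants}
\zeta^S(1+s)=r_S\Bigl(\frac1s+\gamma_S+O(s)\Bigr),\qquad c_S=\gamma_S+\sum_{v\notin S}\frac{\log q_v}{q_v(q_v-1)}.
\end{equation}
By an \emph{$S$-cutoff} we mean a function $W\in C_c^\infty([0,+\infty))$ that equals $1$ near $0$ and satisfies $\int_0^\infty W'(x)\log x\rmd x=c_S$. The last condition can always be arranged by a dilation. We put
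\[
W_X(x)=2W(x/X)-W(x/X^2).
\]
These weights are bounded, and for each $x$ they equal $1$ once $X$ is large. Finally let $I_\id(f)=\sum_{z\in F^\times}f(z)$ be the identity term.

\begin{theorem}\label{thm:main}
Let $F$ be any number field and $f=\bigotimes_vf_v\in C_c^\infty(\G(\AA))$. For every sufficiently large $S$ \textup{(}see Definition~\ref{def:large}\textup{)}, every $S$-cutoff $W$ and every $\varepsilon>0$, we have
\begin{align}
I_\cusp(f)&=I_\id(f)-\frac14\sum_\mu\Tr((\xi_0\otimes\mu)(f))+\sum_{\xi\in F^\times}P_f(\xi)W_X(\num_S\xi)+O(X^{-\frac12+\varepsilon}),\label{eq:maincusp}\\
I_\el(f)&=\sum_\mu\Tr(\mu(f))+\sum_{\xi\in F^\times}P_f(\xi)W_X(\rad_S\xi)+O(X^{-\frac12+\varepsilon})\label{eq:mainell}
\end{align}
as $X\to+\infty$. Here $\mu$ runs over the $1$-dimensional representations of $\G(F)\bs\G(\AA)^1$, and all sums converge absolutely for each $X$.
\end{theorem}

Formula \eqref{eq:mainell} is Theorem~\ref{thm:cheng} with $\Sigma(\square)$, $\Sigma(0)$ and the Eisenstein term removed. The main formula is \eqref{eq:maincusp}, in which the hyperbolic, unipotent and continuous terms have been absorbed as well. Let
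\[
I_{\mathrm{disc}}(f)=I_\cusp(f)+\sum_\mu\Tr(\mu(f))-\frac14\sum_\mu\Tr((\xi_0\otimes\mu)(f))
\]
be the discrete part of the trace formula. Then \eqref{eq:maincusp} takes the shape of Theorem~\ref{thm:cheng}:
\[
I_{\mathrm{disc}}(f)-I_\id(f)=\sum_\mu\Tr(\mu(f))-\frac12\sum_\mu\Tr((\xi_0\otimes\mu)(f))+\lim_{X\to+\infty}\sum_{\xi\neq0}P_f(\xi)W_X(\num_S\xi).
\]
One may also keep the ordering fixed while $f$ varies, at the cost of an explicit finite sum (Theorem~\ref{thm:final}). For the functions $f^n$ this sum is $O(n^\varepsilon)$ (Corollary~\ref{cor:hecke}).

The limit is unavoidable: the series diverges in general, and its regularized value depends on the ordering (Remark~\ref{rem:necessary}). The implied constants depend on $f$, $S$, $W$ and $\varepsilon$. We do not prove uniformity in $f$, and we do not treat sharp cutoffs or groups of higher rank.

The proof has four steps.
\begin{itemize}
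\item \textbf{Elementary computations.} We write the geometric side in terms of local densities $\theta_v(T,N)$. The Euler products attached to reducible polynomials have a simple pole. Their constant terms contain exactly the weighted orbital integrals at the places outside $S$.
\item \textbf{Poisson summation.} We apply Poisson summation to the double Dirichlet series $Z(s_1,s_2)=\sum_{\xi\neq0}P_f(\xi)\den_S(\xi)^{-s_1}\num_S(\xi)^{-s_2}$ in a region of absolute convergence.
\item \textbf{Isolation of the constant terms.} Weil's bound, the convexity bound and Bochner's tube theorem continue $(s_1+s_2)Z(s_1,s_2)$ past the origin. The constant terms of $Z$ along the two axes differ by values of the Fourier multiplier $\log|\xi|_v$ applied to $\theta_v$, for $v\in S$.
\item \textbf{Computation of the continuous term.} We show that this multiplier is the difference between a weighted character and a weighted orbital integral. The rest of the continuous term is exactly $\frac12\sum_\mu\Tr((\xi_0\otimes\mu)(f))$ when $S$ is large.
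\end{itemize}

Several ideas come from earlier work. For holomorphic forms over $\QQ$, summing by numerators amounts to inserting the adjoint $L$-value into the Petersson formula. This route to the trace formula goes back to Zagier \cite{Zag77} and to Rudnick's thesis \cite{Rud90}; see \cite{JZ87} for the related Rankin--Selberg method. Sakellaridis \cite{Sak18} showed that its local content is the Fourier transform in $T$. We do not use the Kuznetsov formula here. The convex hull argument is standard for multiple Dirichlet series \cite{DGH03}. Fourier transforms of weighted orbital integrals are studied in \cite{AHS86,Art94,Hof97}, and the weighted character at the trivial inducing character is computed over $\RR$ and $\QQ_p$ in \cite{Che26b}. We need a different form of such an identity, and prove it directly.

\subsection{Notations}
\begin{itemize}
\item $|\cdot|_v$ is the normalized absolute value. For finite $v$ we write $\cO_v$, $\fp_v$ and $q_v$ for the valuation ring, its maximal ideal and the size of the residue field. $\cO_S$ is the ring of $S$-integers, $F_S=\prod_{v\in S}F_v$, and $S_\infty$ is the set of archimedean places.
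\item Additive measures are self-dual for $\psi=\bigotimes_v\psi_v$, and $\widehat h(\xi)=\int h(T)\psi(-\xi T)\rmd T$. For a function $m$ on $F_v$, the Fourier multiplier $m(D)$ is defined by $(m(D)h)^{\wedge}=m\widehat h$. On functions of $(T,N)$ both operations act in $T$.
\item $\cK=\prod_v\cK_v$ is the standard maximal compact subgroup, with $\cK_v$ of volume $1$ for $\mathrm{d}k$. The norm $\|(x,y)\|_v$ is the $\cK_v$-invariant function on $F_v^2$ with $\|(x,0)\|_v=|x|_v$. We put $\ell(y)=\log\|(1,y)\|_v$ and $\kappa_v=\int_{F_v}\|(1,y)\|_v^{-2}\rmd y$.
\item We write
\[
b(a,d;x)=\begin{pmatrix}a&x\\0&d\end{pmatrix},\qquad u(y)=b(1,1;y),\qquad\bw=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
\item $\lambda_S=r_S/\zeta^S(2)$, and $\langle T\rangle=\prod_{v\in S}(1+|T|_v)$ for $T\in F_S$. We write $x_+=\max(x,0)$, $\sigma=\Re s$ and $\sigma_j=\Re s_j$. The letter $C$ in an exponent denotes an unspecified constant.
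\end{itemize}

\section{Elementary computations}
\begin{definition}\label{def:large}
Choose $C_f\geq1$ such that $C_f^{-1}\leq|a|_\AA\leq C_f$ whenever $f(k^{-1}b(a,d;x)k)\neq0$ for some $k\in\cK$, $d\in\AA^\times$ and $x\in\AA$. A finite set $S$ of places is \emph{large} if it contains $S_\infty$, the places dividing twice the discriminant of $F$, the places where $f_v$ is not the characteristic function of $\cK_v$, and the places with $q_v\leq C_f$.
\end{definition}

From now on $S$ is large. The last condition is used only in Theorem~\ref{thm:continuous}.

\subsection{Local computation}
Fix a place $v$. We write $g=(\begin{smallmatrix}\alpha&\beta\\c&\delta\end{smallmatrix})$ and $c(g)=c$. On $\G(F_v)$ we use the Haar measure $\mathrm{d}g_v=|\det g|^{-2}\rmd\alpha\rmd\beta\rmd c\rmd\delta$. On $\G_N(F_v)$ we use the quotient $\mathrm{d}_Ng$ of $\mathrm{d}\alpha\rmd\beta\rmd c\rmd\delta$ by $\mathrm{d}N$. Put
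\[
\widehat\theta_v(\xi,N)=\int_{\G_N(F_v)}f_v(g)\psi_v(-\xi\Tr g)\rmd_Ng.
\]

\begin{lemma}\label{lem:decay}
We have $\widehat\theta_v(\xi,N)\ll(1+|\xi|_v)^{-3/2}$, uniformly in $N$.
\end{lemma}
\begin{proof}
The critical points of $\Tr$ on the $3$-dimensional manifold $\G_N(F_v)$ are the scalars $z$ with $z^2=N$. Near $z$, write $g=t+Y$ with $t$ scalar and $\Tr Y=0$. Then $t^2+\det Y=N$, so $\Tr g=2z-z^{-1}\det Y+\cdots$, and the critical point is nondegenerate. Stationary phase gives the bound. It is uniform because $N$ lies in a compact subset of $F_v^\times$, the squares are open, and $\G_{t^2N}=t\G_N$.
\end{proof}

Hence the inverse Fourier transform $\theta_v(T,N)$ is continuous. It is the density of the image of $f_v\rmd\alpha\rmd\beta\rmd c\rmd\delta$ under $(\Tr,\det)$, so it has compact support in $F_v\times F_v^\times$. For $T^2\neq4N$ it is the integral of $f_v$ over the conjugacy class with invariants $(T,N)$, for the quotient measure $|c|^{-1}\rmd\alpha\rmd c$. We always use this measure on conjugacy classes.

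For $a,d\in F_v^\times$ we define the weighted orbital integral
\[
\theta_v^{\wt}(a,d)=\kappa_v\int_{\cK_v}\int_{F_v}f_v(k^{-1}b(a,d;x)k)\log\|(a-d,x)\|_v\rmd x\rmd k.
\]
It is continuous and compactly supported.

\begin{lemma}\label{lem:split}
For all $a,d\in F_v^\times$ we have
\begin{equation}\label{eq:split}
\theta_v(a+d,ad)=\kappa_v\int_{\cK_v}\int_{F_v}f_v(k^{-1}b(a,d;x)k)\rmd x\rmd k.
\end{equation}
If $a\neq d$, then $\theta_v^{\wt}(a,d)$ is the integral of
\[
f_v(g)\bigl(\log|c(g)|+\ell(y_a)+\ell(y_d)\bigr)
\]
over the conjugacy class of $b(a,d;0)$, where $(1,y_a)$ and $(1,y_d)$ are the left eigenvectors of $g$ for $a$ and $d$.
\end{lemma}
\begin{proof}
Let $a\neq d$. Up to a null set the class is parametrized by
\begin{equation}\label{eq:param}
g=(\bw u(y))^{-1}b(a,d;x)\bw u(y)=\begin{pmatrix}d+xy&(d-a)y+xy^2\\-x&a-xy\end{pmatrix}.
\end{equation}
Here $y=y_d$ and $|c|^{-1}\rmd\alpha\rmd c=\mathrm{d}x\rmd y$. Write $\bw u(y)=b(t_1,t_2;*)k$ with $k\in\cK_v$, so that $|t_1/t_2|=\|(1,y)\|^{-2}$. Then $g=k^{-1}b(a,d;x')k$ with $\mathrm{d}x=\|(1,y)\|^{-2}\rmd x'$. The measure $\|(1,y)\|^{-2}\rmd y$ on the projective line is $\cK_v$-invariant and has mass $\kappa_v$. This proves \eqref{eq:split} for $a\neq d$, and the case $a=d$ follows by continuity.

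For a row vector $e=(e_1,e_2)$, let $Q_g(e)$ be the determinant with rows $e$ and $eg$. It is a product of two linear forms, and the product of their norms does not change when $g$ is conjugated by $\cK_v$. We have $Q_g=-c(e_2-y_ae_1)(e_2-y_de_1)$, while $Q_{b(a,d;x')}=e_1(x'e_1+(d-a)e_2)$. Thus
\[
\|(a-d,x')\|=|c|\,\|(1,y_a)\|\,\|(1,y_d)\|,
\]
which gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:kloosterman}
Let $v\notin S$ and $q=q_v$. Then $\widehat\theta_v(\xi,N)=0$ unless $N\in\cO_v^\times$. For such $N$ we have $\widehat\theta_v(\xi,N)=1-q^{-2}$ if $|\xi|\leq1$, and
\[
\widehat\theta_v(\xi,N)=q^{-2k}\sum_{\delta\in(\cO_v/\fp_v^k)^\times}\psi_v(-\xi(\delta+N\delta^{-1}))\qquad\text{if }|\xi|=q^k>1.
\]
In the latter case $|\widehat\theta_v(\xi,N)|\leq2|\xi|^{-3/2}$.
\end{lemma}
\begin{proof}
Each residue class modulo $\fp_v^k$ in $\G_N(\cO_v)$ has measure $q^{-3k}$, and the total measure is $1-q^{-2}$. Let $|\xi|=q^k>1$. Left multiplication by $u(y)$ adds $yc$ to the trace, so the classes with $c$ a unit contribute $0$. In the other classes $\delta$ is a unit and the trace is $\delta+(N+\beta c)/\delta$. The sum over $\beta$ gives a factor $q^k$ if $c\equiv0\bmod\fp_v^k$, and $0$ otherwise. The estimate is the Weil--Sali\'e bound for Kloosterman sums in odd residue characteristic.
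\end{proof}

In particular $P_f(\xi)=\sum_{N\in\cN}\prod_v\widehat\theta_v(\xi,N)$ for a finite set $\cN\subseteq\cO_S^\times$ independent of $\xi$. We take $\cN$ to be the set of $S$-units lying in $\det(\operatorname{supp}f_v)$ for all $v\in S$. We write $\theta_S=\prod_{v\in S}\theta_v$.

\subsection{The trace formula}
We use the Tamagawa measures
\[
\mathrm{d}^\times a=\frac1{r_S}\prod_{v\in S}\frac{\mathrm{d}a_v}{|a_v|}\prod_{v\notin S}\frac{\mathrm{d}a_v}{(1-q_v^{-1})|a_v|},\qquad
\mathrm{d}g=\frac1{r_S}\prod_{v\in S}\mathrm{d}g_v\prod_{v\notin S}\frac{\mathrm{d}g_v}{1-q_v^{-1}}
\]
on $\AA^\times$ and $\G(\AA)$. Dividing by $\mathrm{d}\log|a|$ and $\mathrm{d}\log|\det g|$ gives measures for which $F^\times\bs\AA^1$ and $\G(F)\bs\G(\AA)^1$ have volume $1$. For a representation $\pi$ of $\G(\AA)$, we write $\pi(f)$ for the integral of $f(g)\pi(g)$ over $\G(\AA)^1$, and $\pi[f]$ for the integral over $\G(\AA)$.

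A Jacobian computation shows that
\begin{equation}\label{eq:jacobian}
\mathrm{d}g_v=|ad|^{-2}|d|\rmd a\rmd d\rmd x\rmd y\qquad\text{for }g=b(a,d;x)\bw u(y).
\end{equation}
It follows that $\mathrm{d}g=\kappa\rmd^\times a\rmd^\times d\rmd x\rmd k$ for $g=b(a,d;0)u(x)k\in\G(\AA)$, where $\kappa=\lambda_S\prod_{v\in S}\kappa_v$. On $\G(\AA)^1$, with $\log|a/d|$ as the coordinate in the cusp, the constant becomes $\kappa/2$.

Let $\chi=(\chi_1,\chi_2)$ run over the pairs of characters of $F^\times\RR_{>0}\bs\AA^\times$, and put $\chi_s=(\chi_1|\cdot|^s,\chi_2|\cdot|^{-s})$. Let $\pi_\chi$ be the unitarily induced representation and $M(\chi)$ the standard intertwining operator. A prime denotes the derivative in $s$, taken in the compact picture. The trace formula is then as follows. It is \cite[Theorem 6.33]{GJ79}, summed over central characters and written with our measures; see also \cite{FL11} for $F=\QQ$.

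\begin{theorem}\label{thm:traceformula}
We have
\[
I_\id(f)+I_\el(f)+J_\hyp(f)+J_\unip(f)=I_\cusp(f)+\sum_\mu\Tr(\mu(f))-\frac14\sum_\mu\Tr((\xi_0\otimes\mu)(f))+J_\cont(f),
\]
where
\begin{align*}
I_\el(f)&=\sum_{\gamma}\operatorname{vol}(\G_\gamma(F)\bs\G_\gamma(\AA)^1)\int_{\G_\gamma(\AA)\bs\G(\AA)}f(g^{-1}\gamma g)\rmd g,\\
J_\hyp(f)&=\frac\kappa2\sum_{\substack{a,d\in F^\times\\a\neq d}}\int_\cK\int_\AA f(k^{-1}b(a,d;x)k)\sum_v\log\|(a-d,x_v)\|_v\rmd x\rmd k,\\
J_\unip(f)&=\frac\kappa2\sum_{a\in F^\times}\operatorname*{f.p.}_{s=0}\int_\cK\int_{\AA^\times}f(k^{-1}b(a,a;x)k)|x|^{1+s}\rmd^\times x\rmd k,\\
J_\cont(f)&=-\frac1{4\pi}\sum_\chi\int_\RR\Tr\bigl(M(\chi_{\rmi t})^{-1}M'(\chi_{\rmi t})\pi_{\chi_{\rmi t}}(f)\bigr)\rmd t.
\end{align*}
Here $\gamma$ runs over the conjugacy classes with irreducible characteristic polynomial, and $\operatorname{f.p.}$ is the constant term of the Laurent expansion.
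\end{theorem}

\subsection{Global computation}
For $a,d\in\AA^\times$ put
\[
\varphi(a,d)=\kappa\int_\cK\int_\AA f(k^{-1}b(a,d;x)k)\rmd x\rmd k.
\]
This function is smooth and compactly supported. By \eqref{eq:split} it equals $\lambda_S\theta_S(a+d,ad)$ if $a$ and $d$ are units outside $S$, and it vanishes otherwise. For $\delta\in\cO_S$ put
\[
e_S(\delta)=-\sum_{v\notin S}\sum_{i=1}^{v(\delta)}\frac{\log q_v}{q_v^i}\quad(\delta\neq0),\qquad e_S(0)=\gamma_S.
\]
We define the finite sums
\begin{gather*}
A(f)=\frac12\sum_{a,d\in\cO_S^\times}\varphi(a,d),\qquad J^S(f)=\frac12\sum_{a,d\in\cO_S^\times}\varphi(a,d)e_S(a-d),\\
J_S(f)=\frac{\lambda_S}2\sum_{v\in S}\sum_{a,d\in\cO_S^\times}\theta_v^{\wt}(a,d)\prod_{v'\in S-\{v\}}\theta_{v'}(a+d,ad).
\end{gather*}
We write $\Delta=T^2-4N$. For $\Delta\neq0$, let $\eta_\Delta$ be the quadratic or trivial Hecke character attached to $F(\sqrt\Delta)$.

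\begin{proposition}\label{prop:geometric}
We have $P_f(0)=\sum_\mu\Tr(\mu(f))$, $\ J_\hyp(f)+J_\unip(f)=J_S(f)+J^S(f)$, and
\begin{equation}\label{eq:elliptic}
I_\el(f)=\sum_{N\in\cN}\sum_{\substack{T\in\cO_S\\\Delta\neq\square}}\theta_S(T,N)L^S(1,\eta_\Delta)\prod_{v\notin S}\frac{\theta_v(T,N)}{L_v(1,\eta_\Delta)}.
\end{equation}
\end{proposition}
\begin{proof}
The function $N\mapsto\int_{\G_N(\AA)}f\rmd_Ng$ on $\AA^1$ is smooth and compactly supported. Its integral against a character $\mu$ is $\Tr(\mu(f))$. Poisson summation for $F^\times\subseteq\AA^1$ gives the first identity.

For $v\notin S$ and $\delta\in\cO_v$ we have
\[
\int_{\cO_v}\log\max(|\delta|,|x|)\rmd x=-\sum_{i=1}^{v(\delta)}q_v^{-i}\log q_v.
\]
Hence $J_\hyp$ is the part of $J_S+J^S$ with $a\neq d$. The zeta integral in $J_\unip$ is $r_S^{-1}\zeta^S(1+s)$ times an integral over $F_S$ against $\prod_{v\in S}|x_v|^s\rmd x_v$. By \eqref{eq:constants}, its constant term gives the part with $a=d$.

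Finally, let $\gamma$ be elliptic and $E=F(\sqrt\Delta)$. For the Tamagawa measure on $\G_\gamma(\AA)=\AA_E^\times$ the volume factor is $1$. Since $\zeta_E(s)=\zeta_F(s)L(s,\eta_\Delta)$, the quotient measure on the ad\`elic conjugacy class is
\[
L^S(1,\eta_\Delta)\prod_{v\in S}|\omega|_v\prod_{v\notin S}L_v(1,\eta_\Delta)^{-1}|\omega|_v,
\]
where $\omega$ is any nonzero invariant top form defined over $F$. Taking $\omega=c^{-1}\rmd\alpha\wedge\mathrm{d}c$ gives \eqref{eq:elliptic}.
\end{proof}

\section{A Kloosterman-type series}
For $v\notin S$, $N\in\cO_v^\times$ and $\sigma>-1/2$ we define
\[
D_v(s;T,N)=\int_{F_v}\widehat\theta_v(\xi,N)\max(1,|\xi|_v)^{-s}\psi_v(\xi T)\rmd\xi.
\]
We define $D_v^\flat(s;T,N)$ in the same way, with the weight $1$ on $\cO_v$ and $q_v^{-s}$ outside $\cO_v$. Both equal $\theta_v(T,N)$ at $s=0$. Both vanish for $T\notin\cO_v$, since $\widehat\theta_v$ and the weights are invariant under translation by $\cO_v$.

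\begin{lemma}\label{lem:localseries}
Let $T\in\cO_v$ and $q=q_v$. Let $\rho_k$ be the number of square roots of $\Delta$ modulo $\fp_v^k$, with $\rho_0=1$ and $\rho_{-1}=0$. Then
\begin{align*}
D_v(s;T,N)&=\sum_{k\geq0}(\rho_k-\rho_{k-1})q^{-k(1+s)}-q^{-2}(1-q^{-s}),\\
D_v^\flat(s;T,N)&=(1-q^{-2})(1-q^{-s})+q^{-s}\theta_v(T,N).
\end{align*}
\end{lemma}
\begin{proof}
The ball $\cO_v$ contributes $1-q^{-2}$, and the second formula follows. For $k\geq1$, the integral of $\psi_v(\xi x)$ over $|\xi|=q^k$ is $q^k1_{\fp_v^k}(x)-q^{k-1}1_{\fp_v^{k-1}}(x)$. We use this with $x=T-\delta-N\delta^{-1}$ in Lemma~\ref{lem:kloosterman}. The number of $\delta\in(\cO_v/\fp_v^k)^\times$ with $x\in\fp_v^k$ is $\rho_k$. The number with $x\in\fp_v^{k-1}$ is $q\rho_{k-1}$ for $k\geq2$, and $q-1$ for $k=1$. So the shell $|\xi|=q^k$ contributes $(\rho_k-\rho_{k-1})q^{-k(1+s)}$, plus $q^{-2-s}$ if $k=1$.
\end{proof}

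For $T\in\cO_S$ and $N\in\cN$, put $D(s;T,N)=\prod_{v\notin S}D_v(s;T,N)$, and define $D^\flat(s;T,N)$ likewise.

\begin{proposition}\label{prop:series}
These products converge absolutely for $\sigma>0$. The functions $sD$ and $sD^\flat$ extend holomorphically to $\sigma>-1/2$, with polynomial growth in vertical strips. Moreover:
\begin{enumerate}
\item For $\sigma$ in a compact subset of $(-1/2,+\infty)$ we have, uniformly in $T$,
\[
sD(s;T,N)\ll(1+|s|)^C\langle T\rangle^{(-\sigma)_++\varepsilon}.
\]
\item If $\Delta$ is not a square, then $D$ and $D^\flat$ are holomorphic at $0$, with value
\[
L^S(1,\eta_\Delta)\prod_{v\notin S}\theta_v(T,N)L_v(1,\eta_\Delta)^{-1}.
\]
\item Otherwise $T=a+d$ and $N=ad$ with $a,d\in\cO_S^\times$. Put $\nu=1$ if $a\neq d$, and $\nu=1/2$ if $a=d$. Then
\[
D(s;T,N)=\nu\lambda_S\Bigl(\frac1s+c_S+e_S(a-d)+O(s)\Bigr),\qquad D^\flat(s;T,N)=\lambda_S\Bigl(\frac1s+c_S+O(s)\Bigr).
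\]
\end{enumerate}
\end{proposition}
\begin{proof}
We first treat $D$, and write $q=q_v$.

\underline{\emph{Case 1:}} $\Delta\neq0$. If $v(\Delta)=0$, then $\rho_k=1+\eta_\Delta(v)$ for $k\geq1$, so
\begin{equation}\label{eq:goodfactor}
D_v=D_v^\flat=1+\eta_\Delta(v)q^{-1-s}-q^{-2}+q^{-2-s}.
\end{equation}
Thus $D_v/L_v(1+s,\eta_\Delta)=1+O(q^{-2}+q^{-2-2\sigma})$, and the product of these quotients converges absolutely for $\sigma>-1/2$.

If $e=v(\Delta)\geq1$, then $\rho_k=q^{\lfloor k/2\rfloor}$ for $k\leq e$. For $k>e$ the number $\rho_k$ is independent of $k$ and at most $2q^{e/2}$. Hence $D_v/L_v(1+s,\eta_\Delta)\ll e+1$ for $\sigma\geq-1/2$, with an absolute constant. By the product formula $\prod_{v\notin S}q_v^{v(\Delta)}\ll\langle T\rangle^2$. So $D(s)/L^S(1+s,\eta_\Delta)$ is holomorphic and $O(\langle T\rangle^\varepsilon)$, by the divisor bound. The conductor of $\eta_\Delta$ has norm $Q\ll\langle T\rangle^2$. The convexity bound
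\[
sL(1+s,\eta_\Delta)\ll(1+|s|)^CQ^{(-\sigma)_+/2+\varepsilon}
\]
(see \cite[Chapter 5]{IK04}) now gives (1), and (2) is clear.

Suppose that $\Delta=(a-d)^2$ and $j=v(a-d)$. Then $\rho_k=2q^j$ for $k>2j$, so
\[
D_v=1+(1-q^{-1})\sum_{i=1}^jq^{-i-2is}+q^{-j-1-(2j+1)s}-q^{-2}(1-q^{-s}).
\]
Using $(1-q^{-1})\sum_{i=1}^jiq^{-i}=\sum_{i=1}^jq^{-i}-jq^{-j-1}$, we find
\begin{equation}\label{eq:derivative}
D_v(0)=1+q^{-1},\qquad\frac{D_v'(0)}{D_v(0)}=-\frac{\log q}q-\sum_{i=1}^j\frac{\log q}{q^i}.
\end{equation}
Hence $(1-q^{-1-s})D_v$ has value $1-q^{-2}$ at $s=0$, and logarithmic derivative
\[
\frac{\log q}{q(q-1)}-\sum_{i=1}^j\frac{\log q}{q^i}.
\]
Taking the product over $v\notin S$ and multiplying by $\zeta^S(1+s)$ gives (3).

\underline{\emph{Case 2:}} $\Delta=0$. Now $\rho_k=q^{\lfloor k/2\rfloor}$ for all $k$, and
\[
(1-q^{-1-2s})D_v=1-q^{-2-2s}-q^{-2}(1-q^{-s})(1-q^{-1-2s}).
\]
The product of these factors converges absolutely for $\sigma>-1/2$. This gives (1), since only finitely many $T$ occur. Formula \eqref{eq:derivative} holds with $j=\infty$. So the factor has value $1-q^{-2}$ and logarithmic derivative $\log q/(q(q-1))$ at $0$. Since $\zeta^S(1+2s)=\frac12r_S(s^{-1}+2\gamma_S+O(s))$, we get (3).

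Now consider $D^\flat$. If $\Delta$ is not a square, all but finitely many factors are given by \eqref{eq:goodfactor}, and the others are linear in $q^{-s}$. The argument of Case 1 applies. If $\Delta$ is a square, possibly $0$, then $\theta_v(T,N)=1+q^{-1}$ by \eqref{eq:derivative}. So every factor is \eqref{eq:goodfactor} with $\eta_\Delta(v)=1$. This is the product in Case 1 with $j=0$ at all places.
\end{proof}

\section{Poisson summation}
Fix a set $S_0$ with $S_\infty\subseteq S_0\subseteq S$. Theorem~\ref{thm:main} only needs $S_0=S$. Put $h_v(\xi)=|\xi|_v$ for $v\in S_0$, and $h_v(\xi)=\max(1,|\xi|_v)$ for $v\in S-S_0$. The product formula gives
\begin{equation}\label{eq:numerator}
\num_{S_0}(\xi)=\den_S(\xi)\prod_{v\in S}h_v(\xi)\qquad(\xi\in F^\times).
\end{equation}
We define
\[
Z(s_1,s_2)=\sum_{\xi\in F^\times}\frac{P_f(\xi)}{\den_S(\xi)^{s_1}\num_{S_0}(\xi)^{s_2}},\qquad Z^\flat(s)=\sum_{\xi\in F^\times}\frac{P_f(\xi)}{\rad_S(\xi)^s}.
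\]

\begin{lemma}\label{lem:convergence}
The series $Z^\flat(s)$ converges absolutely for $\sigma>1/2$. The series $Z(s_1,s_2)$ converges absolutely when $(\sigma_1,\sigma_2)$ lies in
\[
\Omega_1=\{\sigma_1>-\tfrac12,\ \sigma_2>-\tfrac12,\ \sigma_1+\sigma_2>\tfrac12\}.
\]
\end{lemma}
\begin{proof}
Let $H(\xi)=\prod_v\max(1,|\xi|_v)=H(\xi^{-1})$. By Lemmas~\ref{lem:decay} and~\ref{lem:kloosterman}, $P_f(\xi)\ll H(\xi)^{-3/2+\varepsilon}$.

Consider the $\xi$ with $Y\leq H(\xi)<2Y$. Their numerators and denominators are ideals of $\cO_S$ of norm less than $2Y$, and these ideals determine $\xi$ up to an $S$-unit. Since $\bigl|\log|\xi|_v\bigr|\leq\log2Y$ for all $v$, the unit theorem shows that each pair of ideals occurs $O(Y^\varepsilon)$ times. Also $\num_S\leq\num_{S_0}\leq H$. So this range contributes
\[
\ll Y^{-3/2+(1-\sigma_1)_++(1-\sigma_2)_++\varepsilon}
\]
to the sum of absolute values. On $\Omega_1$ the exponent is negative for small $\varepsilon$, and we can sum over dyadic $Y$.

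For $Z^\flat$ we may assume $1/2<\sigma<1$. Write $\rad(\mathfrak c)$ for the norm of the radical of an ideal $\mathfrak c$. The Euler product of $\sum_{\mathfrak c}\rad(\mathfrak c)^{-\sigma}\mathrm N\mathfrak c^{-(1-\sigma+\varepsilon)}$ converges. Hence $\sum_{\mathrm N\mathfrak c<2Y}\rad(\mathfrak c)^{-\sigma}\ll Y^{1-\sigma+\varepsilon}$, and the same range contributes $O(Y^{1/2-\sigma+\varepsilon})$.
\end{proof}

For $v\in S$ and $|\Re z|<1/2$, put $\theta_{v,z}=h_v^{-z}(D)\theta_v$ and $\theta_{S,z}=\prod_{v\in S}\theta_{v,z}$.

\begin{lemma}\label{lem:riesz}
The function $\theta_{v,z}(T,N)$ is holomorphic in $z$ and continuous in $T$. For $\Re z$ in a compact subset of $(-1/2,1/2)$ we have
\[
\theta_{v,z}(T,N)\ll(1+|z|)^C(1+|T|_v)^{\Re z-1}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:decay}, $h_v^{-z}\widehat\theta_v$ is integrable, uniformly in $z$. This gives the first assertion, and the bound for $T$ in a compact set. If $v\notin S_0$, then $h_v^{-z}\widehat\theta_v$ is invariant under a fixed open subgroup of $F_v$, so $\theta_{v,z}$ has fixed compact support.

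Let $v\in S_0$. By the local functional equation \cite{Tat67}, the inverse Fourier transform of the distribution $|\xi|^{-z}$ equals $\gamma(z,1,\psi_v)|T|^{z-1}$ away from $0$. Hence, for large $T$,
\[
\theta_{v,z}(T,N)=\gamma(z,1,\psi_v)\int_{F_v}\theta_v(T',N)|T-T'|^{z-1}\rmd T'.
\]
The $\gamma$-factor is holomorphic for $\Re z<1$ and grows polynomially in vertical strips.
\end{proof}

Since $\cO_S$ is discrete in $F_S$, comparison with an integral shows that $\sum_{T\in\cO_S}\langle T\rangle^{-1-\varepsilon}$ converges.

\begin{theorem}\label{thm:poisson}
For $-1/2<\sigma_2<0$ and $\sigma_1+\sigma_2>1/2$ we have
\begin{equation}\label{eq:poisson}
Z(s_1,s_2)=\sum_{N\in\cN}\sum_{T\in\cO_S}\theta_{S,s_2}(T,N)D(s_1+s_2;T,N).
\end{equation}
For $\sigma>1/2$ we have the finite expansions
\begin{align}
P_f(0)+Z(s,0)&=\sum_{N\in\cN}\sum_{T\in\cO_S}\theta_S(T,N)D(s;T,N),\label{eq:poissonden}\\
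P_f(0)+Z^\flat(s)&=\sum_{N\in\cN}\sum_{T\in\cO_S}\theta_S(T,N)D^\flat(s;T,N).\label{eq:poissonrad}
\end{align}
\end{theorem}
\begin{proof}
Fix $N$, put $s=s_1+s_2$, and consider the function
\[
\Theta(T)=\prod_{v\in S}\theta_{v,s_2}(T_v,N)\prod_{v\notin S}D_v(s;T_v,N)\qquad(T\in\AA).
\]
By Lemma~\ref{lem:kloosterman}, $D_v=1+O(q_v^{-2}+q_v^{-1/2-\sigma})$ uniformly on $\cO_v$. So the second product is continuous, bounded, and supported on $\prod_{v\notin S}\cO_v$. By Lemma~\ref{lem:riesz}, the first product is $O(\langle T\rangle^{\sigma_2-1})$. As $\sigma_2<0$, the function $\Theta$ is integrable, and $\sum_{T\in F}\Theta(x+T)$ converges absolutely and locally uniformly in $x$.

By Fourier inversion and \eqref{eq:numerator}, we have $\widehat\Theta(0)=0$ and
\[
\widehat\Theta(\xi)=\den_S(\xi)^{-s_1}\num_{S_0}(\xi)^{-s_2}\prod_v\widehat\theta_v(\xi,N)\qquad(\xi\in F^\times).
\]
These values are absolutely summable by the proof of Lemma~\ref{lem:convergence}. Thus the ad\`elic Poisson summation formula \cite[Lemma 4.2.4]{Tat67} applies and gives \eqref{eq:poisson}.

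If $s_2=0$, the first product is the compactly supported function $\theta_S$. The same argument applies, with either $D_v$ or $D_v^\flat$, and the zero frequency now contributes $P_f(0)$.
\end{proof}

\section{Isolation of the constant terms}
We want to evaluate $Z(0,s)$ near $s=0$. Neither side of \eqref{eq:poisson} is known to converge there, so we continue in both variables at once.

\begin{theorem}\label{thm:continuation}
The function $\cZ(s_1,s_2)=(s_1+s_2)Z(s_1,s_2)$ extends holomorphically to the tube over
\[
\Omega=\{\sigma_1>-\tfrac12,\ \sigma_2>-\tfrac12,\ 3\sigma_1+\sigma_2>-\tfrac12\}.
\]
It grows polynomially over compact subsets of $\Omega$.
\end{theorem}
\begin{proof}
Let $\Omega_2=\{\sigma_1>0,\ -\frac12<\sigma_2<0\}$. Multiply \eqref{eq:poisson} by $s_1+s_2$. Over compact subsets of $\Omega_2$, Proposition~\ref{prop:series}(1) and Lemma~\ref{lem:riesz} bound the term indexed by $T$ by
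\[
(1+|s_1|+|s_2|)^C\langle T\rangle^{-1+\max(\sigma_2,-\sigma_1)+\varepsilon}.
\]
So the series continues $\cZ$ to the tube over the connected set $\Omega_1\cup\Omega_2$, with polynomial growth.

By Bochner's theorem \cite[Theorem 2.5.10]{Hor90}, a holomorphic function on a tube with connected open base extends to the tube over the convex hull of the base. The convex hull of $\Omega_1\cup\Omega_2$ is $\Omega$; its vertices are $(-\frac12,1)$ and $(0,-\frac12)$.

A compact subset of $\Omega$ lies in the convex hull of some connected open set $U$ that is relatively compact in $\Omega_1\cup\Omega_2$. For a large integer $C$, the function $\cZ_1=\cZ\cdot((s_1+2)(s_2+2))^{-C}$ is bounded over $U$, say by $B$. If $|w|>B$, then $(\cZ_1-w)^{-1}$ is holomorphic over $U$, hence over its convex hull. So $\cZ_1$ omits the value $w$ there, and $|\cZ_1|\leq B$ on the larger tube.
\end{proof}

Let $v\in S$, and let $m$ be a function on $F_v$ with $m(\xi)\ll1+\bigl|\log|\xi|_v\bigr|$. By Lemma~\ref{lem:decay}, $m(D)\theta_v$ is continuous. We put
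\[
\Lambda_v(m)=\frac{\lambda_S}2\sum_{a,d\in\cO_S^\times}(m(D)\theta_v)(a+d,ad)\prod_{v'\in S-\{v\}}\theta_{v'}(a+d,ad).
\]
This sum is finite. Indeed, $a$ and $d$ are confined to compact subsets of $F_{v'}^\times$ for $v'\neq v$, and then also at $v$ by the product formula. Note that $\Lambda_v(1)=A(f)$.

\begin{theorem}\label{thm:constantterm}
Near $s=0$ we have
\[
Z(0,s)=A(f)\Bigl(\frac1s+c_S\Bigr)+I_\el(f)+J^S(f)-P_f(0)-\sum_{v\in S}\Lambda_v(\log h_v)+O(s).
\]
\end{theorem}
\begin{proof}
The origin lies in $\Omega$, so we need the value of $\cZ$ and of $\partial_2\cZ$ there. We obtain them from two other lines through the origin.

A reducible polynomial with distinct roots comes from two ordered pairs $(a,d)$, and one with a double root comes from one pair. Hence \eqref{eq:poissonden}, Proposition~\ref{prop:series} and \eqref{eq:elliptic} give
\begin{equation}\label{eq:firstline}
\cZ(0,0)=A(f),\qquad\partial_1\cZ(0,0)=c_SA(f)+I_\el(f)+J^S(f)-P_f(0).
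\end{equation}

Next let $-1/2<\Re z<0$. Then $(-z,z)$ lies over $\Omega_2$, where $\cZ$ is given by the series in the proof of Theorem~\ref{thm:continuation}. Only the terms in which $D$ has a pole survive, so
\begin{equation}\label{eq:polar}
\cZ(-z,z)=\frac{\lambda_S}2\sum_{\substack{a,d\in\cO_S^\times\\ad\in\cN}}\theta_{S,z}(a+d,ad).
\end{equation}
For $ad\in\cN$ we have $1+|a+d|_v\asymp\max(|a|_v,|a|_v^{-1})$. By Lemma~\ref{lem:riesz}, the terms of \eqref{eq:polar} are
\[
\ll\exp\Bigl(-\frac12\sum_{v\in S}\bigl|\log|a|_v\bigr|\Bigr),
\]
locally uniformly in the whole strip $|\Re z|<1/2$. By the unit theorem the series is holomorphic there, so \eqref{eq:polar} holds near $z=0$. Differentiating termwise gives
\[
(\partial_2-\partial_1)\cZ(0,0)=-\sum_{v\in S}\Lambda_v(\log h_v).
\]
Together with \eqref{eq:firstline} this proves the theorem.
\end{proof}

\section{Computing the continuous term}
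\subsection{Local computation}
Fix $v\in S$ and a pair $\chi=(\chi_1,\chi_2)$ of unitary characters of $F_v^\times$. Put $\omega=\chi_1/\chi_2$ and $\bw\chi=(\chi_2,\chi_1)$. We realize $\pi_\chi$ on $L^2(F_v)$ by restricting functions to the elements $\bw u(y)$. Then $u(y)$ acts by translation by $y$. From $\bw u(y)\bw=b(y^{-1},y;-1)\bw u(-y^{-1})$ we see that the standard intertwining operator is
\[
(M_v(\chi)h)(x)=\int_{F_v}\omega(y)|y|^{-1}h(x-y)\rmd y,
\]
defined by analytic continuation. We use the normalization
\[
R_v(\chi)=\gamma(0,\omega,\psi_v)M_v(\chi)\colon\pi_\chi\to\pi_{\bw\chi},
\]
which is holomorphic near the unitary axis.

By Tate's local functional equation, $R_v(\chi)h=\omega^{-1}(D)h$ for $h\in C_c^\infty(F_v)$. The operator $R_v(\chi)$ is bounded, as it intertwines irreducible unitary representations. Hence $R_v(\chi)$ is the unitary operator $\omega^{-1}(D)$.

For a function $\Psi$ on $(F_v^\times)^2$ put
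\[
\cM\Psi(\chi)=\iint\Psi(a,d)\chi_1(a)\chi_2(d)|ad|^{-3/2}\rmd a\rmd d.
\]
A function of $(T,N)$ is regarded as a function of $(a,d)$ through $T=a+d$, $N=ad$. By \eqref{eq:jacobian}, the kernel of $\pi_\chi(f_v)$ at $(y,y')$ is the transform $\cM$ of
\begin{equation}\label{eq:kernel}
(a,d)\longmapsto\int_{F_v}f_v\bigl((\bw u(y))^{-1}b(a,d;x)\bw u(y')\bigr)\rmd x.
\end{equation}
In view of \eqref{eq:param}, this gives $\Tr\pi_\chi(f_v)=\cM\theta_v(\chi)$.

\begin{theorem}\label{thm:local}
We have
\[
-\frac12\Tr\bigl(R_v(\chi)^{-1}R_v'(\chi)\pi_\chi(f_v)\bigr)=\cM\bigl(\log|D|\,\theta_v+\theta_v^{\wt}\bigr)(\chi).
\]
The integral converges absolutely. Both sides are rapidly decreasing in $\chi$ if $v$ is archimedean, and bounded with compact support if $v$ is finite.
\end{theorem}
\begin{proof}
We drop $v$ from the notation and write $R=R(\chi)$.

\underline{\emph{Step 1:}} \emph{The logarithmic derivative.} A smooth vector $h$ satisfies $|h(y)|\leq\|(1,y)\|^{-1}\sup_{\cK_v}|h|$. So $\ell h\in L^2$ and $h\in L^{3/2}$. By the Hausdorff--Young inequality $\widehat h\in L^3$, and hence $\log|\eta|\,\widehat h(\eta)$ is square integrable near $0$. It is square integrable near infinity because $h$ is smooth under translations. Thus $h$ lies in the domain of each of the operators
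\[
B=1+\ell\qquad\text{and}\qquad B=1+\bigl|\log|D|\bigr|.
\]

If $v$ is finite, $B\pi_\chi(f)$ has bounded rank and norm, and vanishes for $\chi$ outside a compact set. If $v$ is archimedean, these estimates and the Sobolev inequality on $\cK_v$ give $\|Bh\|\ll\sum_i\|\pi_\chi(X_i)h\|$, uniformly in $\chi$, for finitely many fixed $X_i$ in the enveloping algebra. Let $(e_j)$ be an orthonormal basis adapted to the $\cK_v$-types. For any $f'\in C_c^\infty(\G(F_v))$, the sum $\sum_j\|\pi_\chi(f')e_j\|$ is finite and rapidly decreasing in $\chi$. Indeed, the kernel of $\pi_\chi(f')$ on $\cK_v\times\cK_v$ is the Mellin transform of a smooth compactly supported function. Hence $B\pi_\chi(f)$ is of trace class, with rapidly decreasing trace norm.

A vector that is constant in the compact picture of $\pi_{\chi_s}$ becomes $\rme^{-2s\ell}h$ in $L^2(F_v)$. For the target $\pi_{\bw(\chi_s)}$ it becomes $\rme^{2s\ell}h$. So in the compact picture
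\[
R(\chi_s)=\rme^{-2s\ell}\,R\,|D|^{-2s}\,\rme^{-2s\ell}\qquad(s\in\rmi\RR).
\]
On a smooth vector we may differentiate these three unitary groups, and we get
\[
-\tfrac12R^{-1}R'=R^{-1}\ell R+\log|D|+\ell.
\]
Since $R$ is a unitary intertwining operator,
\begin{equation}\label{eq:threeterms}
-\tfrac12\Tr(R^{-1}R'\pi_\chi(f))=\Tr(\ell\pi_{\bw\chi}(f))+\Tr(\log|D|\,\pi_\chi(f))+\Tr(\ell\pi_\chi(f)).
\end{equation}
This proves the assertions on the decay in $\chi$.

We shall use that $\Tr(U_jV)\to\Tr(UV)$ when $V$ is of trace class and the uniformly bounded operators $U_j$ converge strongly to $U$. Taking $V=B\pi_\chi(f)$, we may compute the traces in \eqref{eq:threeterms} by truncating $\ell$ and $\log|\cdot|$ smoothly and passing to the limit.

\underline{\emph{Step 2:}} \emph{The multiplication operators.} For $m\in C_c^\infty(F_v)$, the trace of $m\pi_\chi(f)$ is the integral of $m(y)$ against the kernel on the diagonal. Let $m$ tend to $\ell$, and note that $\ell(y)\|(1,y)\|^{-2}$ is integrable. By \eqref{eq:kernel} and \eqref{eq:param}, $\Tr(\ell\pi_\chi(f))$ is the transform $\cM$ of the integral of $f(g)\ell(y_d)$ over the class of $b(a,d;0)$. Exchanging $a$ and $d$, we see that $\Tr(\ell\pi_{\bw\chi}(f))$ is the transform at $\chi$ of the integral of $f(g)\ell(y_a)$.

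\underline{\emph{Step 3:}} \emph{The Fourier multiplier.} Let $m\in C_c^\infty(F_v)$ be even, with $|m(\eta)|\leq\bigl|\log|\eta|\bigr|$. Then $m(D)=\int\widehat m(y)\pi_\chi(u(y))\rmd y$. Let $\theta^{(y)}$ be the density attached to $g\mapsto f(u(-y)g)$. Then
\[
\Tr(m(D)\pi_\chi(f))=\int_{F_v}\widehat m(y)\cM\theta^{(y)}(\chi)\rmd y=\cM\Phi_m(\chi),\qquad\text{where }\Phi_m=\int_{F_v}\widehat m(y)\theta^{(y)}\rmd y.
\]
To justify the interchange, choose a test function $f^*\geq|f|$. Then $\cM|\theta^{(y)}|(1)\leq\Tr(\pi_1(u(y))\pi_1(f^*))$, which is bounded in $y$.

Since $\Tr(u(y)g)=\Tr g+y\,c(g)$, we have
\begin{equation}\label{eq:phihat}
\widehat\Phi_m(\xi,N)=\int_{\G_N(F_v)}f(g)\,m(\xi c(g))\,\psi(-\xi\Tr g)\rmd_Ng.
\end{equation}
The matrices in $\G_N$ with a given bottom row $(c,\delta)$ form an orbit $\{u(y)g_0\}$, and $\mathrm{d}_Ng=\mathrm{d}y\rmd c\rmd\delta$. On the support of $f$, the row $(c,\delta)$ is bounded. The integral over $y$ is the Fourier transform, at $\xi c$, of a function in a bounded subset of $C_c^\infty(F_v)$. Therefore
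\begin{equation}\label{eq:phibound}
\widehat\Phi_m(\xi,N)\ll\int_{|c|\ll1}\frac{\bigl|\log|\xi c|\bigr|}{(1+|\xi c|)^2}\rmd c\ll\frac{1+\bigl|\log|\xi|\bigr|}{1+|\xi|},
\end{equation}
uniformly in $m$ and $N$. The right side lies in $L^{3/2}(F_v)$.

Now let $m$ tend to $\log|\cdot|$ pointwise on $F_v^\times$. The function $f\log|c|$ is integrable on $\G_N(F_v)$. Let $\theta^{\log}(T,N)$ be its integral over the class with invariants $(T,N)$. Then \eqref{eq:phihat} tends to the Fourier transform of
\[
\Phi=\log|D|\,\theta+\theta^{\log}.
\]
By \eqref{eq:phibound}, dominated convergence and the Hausdorff--Young inequality, $\Phi_m(\cdot,N)\to\Phi(\cdot,N)$ in $L^3(F_v)$, boundedly in $N$.

The map $(a,d)\mapsto(T,N)$ is two-to-one, with $\mathrm{d}a\rmd d=|T^2-4N|^{-1/2}\rmd T\rmd N$. Here $N$ stays in a compact subset of $F_v^\times$, so $|T^2-4N|^{-1/2}$ is bounded in $L^{3/2}(\mathrm{d}T)$. H\"older's inequality gives $\cM\Phi_m\to\cM\Phi$. It also shows that $\cM(\log|D|\,\theta)$ converges absolutely. Hence
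\[
\Tr(\log|D|\,\pi_\chi(f))=\cM(\log|D|\,\theta+\theta^{\log})(\chi).
\]
By Lemma~\ref{lem:split}, $\theta^{\log}$ and the two integrals in Step 2 add up to $\theta^{\wt}$. The theorem now follows from \eqref{eq:threeterms}.
\end{proof}

\subsection{Global computation}
\begin{theorem}\label{thm:continuous}
If $S$ is large, then
\[
J_\cont(f)=\frac12\sum_\mu\Tr((\xi_0\otimes\mu)(f))+J_S(f)+\sum_{v\in S}\Lambda_v(\log|\cdot|_v).
\]
\end{theorem}
\begin{proof}
Let $\omega=\chi_1/\chi_2$. On vectors fixed by $\prod_{v\notin S}\cK_v$, the Gindikin--Karpelevich formula and the global functional equation give
\[
M(\chi_s)=\frac{L^S(2s,\omega)}{L^S(1+2s,\omega)}\bigotimes_{v\in S}M_v(\chi_s)=\frac{L^S(1-2s,\omega^{-1})}{L^S(1+2s,\omega)}\bigotimes_{v\in S}R_v(\chi_s).
\]
Accordingly $J_\cont(f)$ is the sum of a scalar part and a local part.

\underline{\emph{The scalar part.}} It equals $\sum_\chi E_\chi(0)$, where
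\[
E_\chi(\epsilon)=\frac1{2\pi}\int_\RR\Bigl(\frac{(L^S)'}{L^S}(1+\epsilon+2\rmi t,\omega)+\frac{(L^S)'}{L^S}(1+\epsilon-2\rmi t,\omega^{-1})\Bigr)\Tr\pi_{\chi_{\rmi t}}(f)\rmd t.
\]
Fix $\chi$. The trace $\Tr\pi_{\chi_{\rmi t}}(f)$ is an integral of $\varphi(a,d)\chi_1(a)\chi_2(d)|a|^{2\rmi t}$ over $|ad|=1$. By Definition~\ref{def:large}, it has the form $\int\varphi_\chi(\tau)\rme^{2\rmi t\tau}\rmd\tau$, with $\varphi_\chi$ smooth and supported in $|\tau|\leq\log C_f$.

For $\epsilon>0$, the bracket is an absolutely convergent combination of the functions $q_v^{\pm2\rmi kt}$ with $v\notin S$ and $k\geq1$. Since $q_v>C_f$, we have $\varphi_\chi(\mp k\log q_v)=0$. Hence $E_\chi(\epsilon)=0$.

Now let $\epsilon\to0$. By the classical zero-free region for a fixed Hecke character \cite[Chapter 5]{IK04}, $(L^S)'/L^S$ minus its polar part is continuous and of polynomial growth on $\Re s\geq1$. If $\omega\neq1$ there is no pole, so $E_\chi(0)=0$. If $\chi=(\mu,\mu)$, the polar parts add up to $-2\epsilon/(\epsilon^2+4t^2)$. This vanishes for $\epsilon=0$, $t\neq0$, and it tends to $-\pi$ times the Dirac measure at $t=0$ as $\epsilon\to0$. Thus
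\[
0=E_\chi(0)-\tfrac12\Tr((\xi_0\otimes\mu)(f)).
\]

\underline{\emph{The local part.}} Define $\Psi$ on $(\AA^\times)^2$ by
\[
\Psi(a,d)=\lambda_S|ad|^{-1/2}\sum_{v\in S}\bigl(\log|D|\,\theta_v+\theta_v^{\wt}\bigr)(a_v,d_v)\prod_{v'\in S-\{v\}}\theta_{v'}(a_{v'}+d_{v'},a_{v'}d_{v'})
\]
if $a$ and $d$ are units outside $S$, and by $0$ otherwise. Let $\widehat\Psi(\chi)=\iint\Psi(a,d)\chi_1(a)\chi_2(d)\rmd^\times a\rmd^\times d$.

On the vectors fixed by $\prod_{v\notin S}\cK_v$ we have $\pi_\chi[f]=(r_S\zeta^S(2))^{-1}\bigotimes_{v\in S}\pi_{\chi_v}(f_v)$, and the constant equals $\lambda_Sr_S^{-2}$. So Theorem~\ref{thm:local} gives, for every pair $\chi$ of unitary Hecke characters,
\[
-\frac12\sum_{v\in S}\Tr\bigl(R_v^{-1}R_v'\,\pi_\chi[f]\bigr)=\widehat\Psi(\chi).
\]
Moreover $\pi(f)=\frac1{2\pi}\int_\RR(\pi\otimes|\det|^{\rmi t'})[f]\rmd t'$. We substitute $t_1=t'+t$ and $t_2=t'-t$, which has Jacobian $2$. The local part becomes
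\[
\frac12\sum_\chi\iint_{\RR^2}\widehat\Psi(\chi_1|\cdot|^{\rmi t_1},\chi_2|\cdot|^{\rmi t_2})\frac{\mathrm{d}t_1\rmd t_2}{(2\pi)^2}.
\]
The trace norm estimates in the proof of Theorem~\ref{thm:local} justify these steps and show that the expression converges absolutely.

The function $\Psi$ is continuous and integrable. Its periodization over $(F^\times)^2$ is a locally finite sum, by the product formula as in the definition of $\Lambda_v$, and so it is continuous. By Fourier inversion on $(F^\times\bs\AA^\times)^2$, the local part is
\[
\frac12\sum_{a,d\in F^\times}\Psi(a,d)=J_S(f)+\sum_{v\in S}\Lambda_v(\log|\cdot|_v).\qedhere
\]
\end{proof}

\subsection{The main result}
For a finite place $v$ put $m_v(\xi)=\log\min(1,|\xi|_v)+q_v^{-1}\log q_v$. The case $S_0=S$ of the following theorem is Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:final}
Let $S$ be large and $S_\infty\subseteq S_0\subseteq S$. For every $S_0$-cutoff $W$ we have
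\[
\sum_{\xi\in F^\times}P_f(\xi)W_X(\num_{S_0}\xi)=I_\cusp(f)-I_\id(f)+\frac14\sum_\mu\Tr((\xi_0\otimes\mu)(f))+\sum_{v\in S-S_0}\Lambda_v(m_v)+O(X^{-\frac12+\varepsilon}).
\]
For every $S$-cutoff $W$, formula \eqref{eq:mainell} holds.
\end{theorem}
\begin{proof}
Insert Proposition~\ref{prop:geometric} and Theorem~\ref{thm:continuous} into Theorem~\ref{thm:traceformula}. The term $J_S(f)$ cancels, and we get
\[
I_\el(f)+J^S(f)-P_f(0)-\sum_{v\in S}\Lambda_v(\log|\cdot|_v)=I_\cusp(f)-I_\id(f)+\frac14\sum_\mu\Tr((\xi_0\otimes\mu)(f)).
\]
By \eqref{eq:constants}, $c_S-c_{S_0}=\sum_{v\in S-S_0}q_v^{-1}\log q_v$. Also $\Lambda_v(1)=A(f)$, and $\log|\xi|_v-\log h_v(\xi)=\log\min(1,|\xi|_v)$ for $v\in S-S_0$. So Theorem~\ref{thm:constantterm} becomes
\[
Z(0,s)=A(f)\Bigl(\frac1s+c_{S_0}\Bigr)+V+O(s),
\]
where $V$ is the main term in the statement.

The Mellin transform of $W$ is
\[
\widetilde W(s)=-\frac1s\int_0^\infty W'(x)x^s\rmd x=\frac1s-c_{S_0}+O(s).
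\]
It has no other pole and decays rapidly in vertical strips. By Lemma~\ref{lem:convergence}, the sum below converges absolutely and equals $\frac1{2\pi\rmi}\int_{\sigma=1}\widetilde W(s)X^sZ(0,s)\rmd s$. By Theorem~\ref{thm:continuation} we may move the contour to $\sigma=-1/2+\varepsilon$, crossing only the pole at $0$. This gives
\begin{equation}\label{eq:logarithm}
\sum_{\xi\in F^\times}P_f(\xi)W(\num_{S_0}(\xi)/X)=A(f)\log X+V+O(X^{-\frac12+\varepsilon}).
\end{equation}
Twice this formula at $X$, minus the same formula at $X^2$, is the first assertion.

By \eqref{eq:poissonrad} and Proposition~\ref{prop:series}, $sZ^\flat(s)$ is holomorphic and of polynomial growth for $\sigma>-1/2$. Using \eqref{eq:elliptic} as well, we get
\[
Z^\flat(s)=A^\flat\Bigl(\frac1s+c_S\Bigr)+I_\el(f)-P_f(0)+O(s),\qquad A^\flat=\lambda_S\sum_{N\in\cN}\sum_{\substack{T\in\cO_S\\\Delta=\square}}\theta_S(T,N).
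\]
The same contour shift proves \eqref{eq:mainell}.
\end{proof}

\begin{remark}\label{rem:necessary}
If $f\geq0$ and $f(1)>0$, then $A(f)>0$, and \eqref{eq:logarithm} shows that $\sum_\xi P_f(\xi)$ diverges logarithmically.

Suppose instead that the split orbital integrals of some $f_v$ vanish. Then $\varphi=0$, so $A(f)$ and the Eisenstein term vanish, and no dilation of $W$ matters. For large $S$, \eqref{eq:logarithm} gives
\[
I_\cusp(f)=I_\id(f)+\lim_{X\to+\infty}\sum_{\xi\neq0}P_f(\xi)W(\num_S(\xi)/X).
\]
Even then the ordering matters. For example, let $F=\QQ$, let $f_\infty$ be a pseudo-coefficient of the discrete series of even weight $k\geq4$, and let $f$ be the unit of the spherical Hecke algebra at the finite places, normalized so that $I_\cusp(f)=\dim S_k(\SL_2(\ZZ))$. By the Eichler--Selberg formula, $I_\cusp(f)-I_\id(f)-I_\el(f)=-1/2$. So the limits of the sums over $\xi$ in \eqref{eq:maincusp} and \eqref{eq:mainell} differ by $1/2$.
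\end{remark}

We finally return to the functions of Theorem~\ref{thm:cheng}. Let $F=\QQ$ and $2,\infty\in S_0$. Fix $f_\infty\in C_c^\infty(\RR_{>0}\bs\G(\RR))$, and $f_p\in C_c^\infty(\G(\QQ_p))$ for the primes $p\in S_0$. Let $n=\prod_pp^{n_p}$ be prime to $S_0$. For $p\notin S_0$, let $f_p^n$ be $p^{-n_p/2}$ times the characteristic function of the integral matrices whose determinant has valuation $n_p$. We multiply $f_\infty$ by a fixed cutoff in $|\det|/n$, which makes it compactly supported without changing $f^n$ on $\G(\AA)^1$. Let $\tau(n)$ be the number of divisors of $n$.

\begin{corollary}\label{cor:hecke}
Let $W$ be an $S_0$-cutoff. Then, with an implied constant independent of $n$,
\[
I_\cusp(f^n)=\lim_{X\to+\infty}\sum_{\xi\in\QQ^\times}P_{f^n}(\xi)W_X(\num_{S_0}\xi)+O(\tau(n)\log2n).
\]
\end{corollary}
\begin{proof}
We have $I_\id(f^n)\ll1$. Only $O(1)$ characters $\mu$ contribute to the Eisenstein term, and each contributes $O(\tau(n))$. We can take $C_{f^n}\ll\sqrt n$, so there is a large set $S$ whose primes are all $O(n)$. By Theorem~\ref{thm:final} it remains to bound $\sum_{p\in S-S_0}\Lambda_p(m_p)$.

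Let $p\in S-S_0$, $t_p=p^{-n_p/2}(1+p^{-1})$ and $v_p(ad)=n_p$. By \eqref{eq:split}, $\theta_p(a+d,ad)$ is $t_p$ if $a,d\in\ZZ_p$, and $0$ otherwise. For $\xi\in\ZZ_p$, counting lattices of index $p^{n_p}$ gives
\[
\widehat\theta_p(\xi,ad)=p^{-n_p/2}(1-p^{-2})\sum_{j=0}^{n_p}p^{-j}\leq t_p.
\]
Moreover $\int_{\ZZ_p}\log|\xi|_p\,\psi_p(\xi T)\rmd\xi=-\log p\sum_ip^{-i}$, where $i$ runs over the positive integers with $p^i\geq|T|_p$. Hence
\[
(m_p(D)\theta_p)(a+d,ad)\ll\frac{t_p\log p}{\max(p,|a+d|_p)}.
\]
We also have $\lambda_S\prod_{p\in S-S_0}t_p=\lambda_{S_0}n^{-1/2}$. By homogeneity at $\infty$, $\prod_{v\in S_0}\theta_v\ll n^{1/2}$.

A pair $(a,d)$ contributing to $\Lambda_p(m_p)$ has $|a|_\infty\asymp|d|_\infty\asymp\sqrt n$ and bounded valuations on $S_0$. It satisfies $0\leq v_{p'}(a)\leq n_{p'}$ for the primes $p'\notin S_0\cup\{p\}$. So for each $k\geq1$ there are $O(\tau(n))$ such pairs with $\max(p,|a+d|_p)=p^k$, and there are none unless $p^k\ll n$. Therefore
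\[
\sum_{p\in S-S_0}\Lambda_p(m_p)\ll\tau(n)\sum_{p^k\ll n}\frac{\log p}{p^k}\ll\tau(n)\log2n.\qedhere
\]
\end{proof}

\end{document}
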